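\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hO}{\widehat{\cO}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsl}{\mathfrak{sl}}
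\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\cotimes}{\mathbin{\widehat{\otimes}}}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\As}{As}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coker}{coker}

\title{D\'ecalage and the plectic de Rham comparison for Hilbert modular varieties at all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a totally real field, let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_2$ over $F$, and let $p$ be any prime. The $\pi$-part of the $p$-adic \'etale cohomology of the Hilbert modular variety is a tensor induction, and the $\pi$-part of its de Rham cohomology carries one partial Hodge filtration for each embedding of $F$. We prove that, for a suitable global identification with the tensor induction, the de Rham comparison isomorphism carries each partial filtration to the Hodge filtration of the corresponding tensor factor. For $p$ totally split and prime to the level, this is the assertion about filtrations in a conjecture of Loeffler and Zerbes, who asked for an extension to other primes. Here $p$ may be inert or ramified, and $\pi$ may be arbitrarily ramified at $p$. The proof uses the d\'ecalage functor to interpolate a $B_{\dR}^+$-lattice as one weight varies, and partial Frobenius maps at auxiliary primes to recognize the tensor factors.
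\end{abstract}

\section{Introduction}

\subsection{Overview}

Let $p$ be a prime and let $F$ be a totally real field of degree $d\ge 2$. The \emph{plectic conjectures} of Nekov\'a\v{r} and Scholl \cite{NS1,NS2} predict that the cohomology of a Hilbert modular variety for $F$ behaves like that of a product of $d$ curves. In \'etale cohomology, the action of $G_\Q$ should extend to a group containing a product of $d$ Galois groups. In de Rham cohomology, the Hodge filtration is refined by $d$ \emph{partial Hodge filtrations}, which come from the splitting of the cotangent bundle into line bundles.

Both product structures are visible on the part of the cohomology cut out by a cusp form. The \'etale realization is the tensor induction of a two-dimensional representation, by work of Brylinski--Labesse \cite{BL} and Nekov\'a\v{r} \cite{Nek}. The de Rham realization inherits the partial filtrations. However, the first structure is found by computing traces of Frobenius and the second by differential geometry, and neither construction refers to the other. The purpose of this paper is to show that $p$-adic Hodge theory matches them.

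This was conjectured by Loeffler and Zerbes \cite[\S 1]{LZ} when $p$ splits completely in $F$ and does not divide the level. They proved their conjecture for $d=2$ under additional hypotheses, and obtained partial results for general $d$ under conditions on slopes. They also raised the problem of extending it to primes which are not totally split. Their methods use the ordinary locus and finite slope eigenforms. Ours use no integral model at $p$.

\subsection{Main results}

Let $L/\Q_p$ be a sufficiently large finite extension, and let $\Sigma$ be the set of embeddings $F\to L$. Let $\pi$ be a cohomological cuspidal automorphic representation of $\GL_2(\mathbb{A}_F)$, with Galois representation $\rho_\pi$. Write $V(\pi)$ and $D(\pi)$ for its multiplicity spaces in the middle \'etale and de Rham cohomology. Let $\As(\pi)$ be the tensor induction of $\rho_\pi$ to $G_\Q$. Its restriction to $G_L$ is a tensor product $\bigotimes_{\sigma\in\Sigma}\rho_\sigma$, and we put $D_\sigma=(\rho_\sigma\otimes_LB_\dR)^{G_L}$. By de Rham comparison, in the form given in \cite{Scholze,DLLZ2}, any $G_\Q$-isomorphism $\psi\colon V(\pi)\to\As(\pi)$ induces an isomorphism
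\[
\psi_\dR\colon D(\pi)\longrightarrow \bigotimes_{\sigma\in\Sigma}D_\sigma .
\]

\begin{thm}[see Theorem~\ref{thm:main}]\label{thm:intro1}
For every $F$, $p$ and $\pi$ as above, there is a $G_\Q$-isomorphism $\psi\colon V(\pi)\to\As(\pi)$ such that
\begin{equation}\label{eq:main}
\psi_\dR\bigl(\Fil_\tau^jD(\pi)\bigr)=\Fil^jD_\tau\otimes\bigotimes_{\sigma\ne\tau}D_\sigma
\qquad(j\in\Z)
\end{equation}
for every $\tau\in\Sigma$. If $\pi$ does not have complex multiplication, then $\psi$ is unique up to a scalar.
\end{thm}

The usual comparison theorem gives this only for the total Hodge filtration, which does not determine the partial ones even when it is a full flag. For example, if $d=2$ and the two weights differ, then the partial filtration for the smaller weight is a plane which the total filtration confines only to a one-parameter family.

The closest result valid at all primes is due to Jiang and Pan \cite{JP}. For forms without complex multiplication, they use partial Sen operators to construct a plectic Galois action on localized completed cohomology. Sen operators describe the graded pieces of the filtrations in \eqref{eq:main}, whereas Theorem~\ref{thm:intro1} identifies the filtrations themselves. Jiang \cite{Jiang} has also constructed a multifiltration on a period sheaf at infinite level, with applications to classicality. For the local plectic conjecture with coefficients prime to $p$, see \cite{LH,DHKZ}.

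We deduce Theorem~\ref{thm:intro1} from a statement about the lattice
\[
\fL_\tau(\pi)=\sum_j\Fil^j_\tau D(\pi)\otimes t^{-j}B_\dR^+\ \subset\ V(\pi)\otimes_LB_\dR .
\]

\begin{thm}[see Theorem~\ref{thm:interp}]\label{thm:intro2}
Fix $\tau$, and fix the weights at the other embeddings. Take the middle cohomology with coefficients at $\tau$ in a completed enveloping algebra of $\fsl_2$, extend scalars to $B_\dR$, and invert a suitable Hecke operator. The resulting module contains a $B_\dR^+$-submodule which specializes onto the lattices $\fL_\tau$ in every weight at $\tau$, and which is determined by its specializations in large weights.
\end{thm}

\subsection{Partial Frobenius maps and d\'ecalage}

We now explain how the two theorems are related. The identity \eqref{eq:main} holds exactly when $\fL_\tau(\pi)$ is stable under the matrix algebra $\End(\rho_\tau)$. We show that this algebra is spanned by partial Frobenius maps at split primes $\ell\ne p$. These maps act on cohomology with arbitrary $p$-adic coefficients, so they vary with the weight. When the weight at $\tau$ is much larger than the others, the partial filtration at $\tau$ is a step of the total one, and \eqref{eq:main} is automatic. Theorem~\ref{thm:intro2} then carries stability from large weights to all weights, one embedding at a time. The use of partial Frobenius maps on $V(\pi)$ is due to Nekov\'a\v{r} \cite{Nek}, and the idea of testing plectic identities in very general weights is due to Jiang and Pan \cite{JP}.

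To prove Theorem~\ref{thm:intro2}, we need a description of $\fL_\tau$ which makes sense for coefficients that are not de Rham. The direct image of the period sheaf $\bB_\dR^+$ is a de Rham complex in which every differential carries a factor $t^{-1}$. We want to keep this factor in the direction $\tau$ and remove it in the others. The d\'ecalage functor of Berthelot--Ogus \cite{BO}, used as in \cite{BMS}, removes it in all directions. However, with coefficients in the enveloping algebra, every local cohomology class modulo $t$ is divisible by the differential in the direction $\tau$. For these coefficients, full d\'ecalage therefore agrees with the partial operation that we want, up to one factor of $t$. The local calculation is an instance of the geometric Sen theory of Pan \cite{Pan1} and Rodr\'iguez Camargo \cite{RC}.

\subsection{Followup questions}

At totally split primes of good reduction, the conjecture of \cite{LZ} also contains an assertion about crystalline partial Frobenius maps. We do not address that assertion; our results concern filtrations. We return to this and some other questions in Section~\ref{sec:future}.

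\section{Notation}

Fix inclusions $F\subset\Qbar\subset\Qbar_p$ and an isomorphism $\Qbar_p\simeq\mathbb{C}$. Let $G'\subset G_\Q$ be the absolute Galois group of the Galois closure of $F$. We take $L\subset\Qbar_p$ to contain this Galois closure, so that $G_L\subset G'$, and we enlarge $L$ when convenient. Unlabelled tensor products of vector spaces are over $L$. Put $C=\mathbb{C}_p$, $B^+=B^+_\dR$ and $B=B^+[1/t]$, where $t$ is the usual cyclotomic period.

\subsection{Coefficient modules}

\begin{nota}
Fix an integer $w$. A \emph{weight} is a tuple $k\in\Z_{\ge0}^\Sigma$ with all $k_\sigma\equiv w\pmod 2$. Put $m_\sigma=(w-k_\sigma)/2$ and
\[
E_k=\bigotimes_{\sigma\in\Sigma}E_\sigma,\qquad E_\sigma=\operatorname{Sym}^{k_\sigma}(L^2)\otimes{\det}^{m_\sigma},
\]
where $\GL_2(F\otimes\Q_p)$ acts on $E_\sigma$ through $\sigma$.

Let $K=K^pK_p\subset\GL_2(\mathbb{A}_{F,f})$ be a neat compact open subgroup. Since we may shrink $K$, we assume that $K_p=K_1\times K_0$, where $K_1$ is the principal congruence subgroup of $\SL_2(\cO_F\otimes\Z_p)$ of some level $p^c$ with $c\ge3$, and $K_0$ is the group of scalars congruent to $1$ modulo $p^c$. Let $Y/\Q$ be the Hilbert modular variety of level $K$. Let $\bH=\cO_L[T_\fl,S_\fl^{\pm1}]$ be the abstract Hecke algebra at the primes away from $p$ and the level.
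\end{nota}

\begin{defn}
A \emph{coefficient module} is a left module $W$ over the noetherian ring $\Lambda=\cO_L[[K_1]]$. We let $K_0$ act on $W$ by the $w$-th power of the norm. Global units in $K$ then act trivially, so $W$ defines a local system on $Y(\mathbb{C})$. We write $H^n(Y,W)$ and $H^n_c(Y,W)$ for its cohomology.
\end{defn}

\begin{rmk}\label{rmk:natural}
Triangulating the Borel--Serre compactification shows that either kind of cohomology is computed by $\mathcal{C}^\bullet\otimes_\Lambda W$, for a bounded complex $\mathcal{C}^\bullet$ of finite free right $\Lambda$-modules. It therefore commutes with products and filtered colimits. For finitely generated $W$, it is the inverse limit of the cohomology of the finite quotients of $W$. Hence an endomorphism of the functor $H^n(Y,-)$ or $H^n_c(Y,-)$ on finite modules extends uniquely to all coefficient modules. By comparison with \'etale cohomology, this applies in particular to the action of $G_\Q$.
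\end{rmk}

\begin{nota}
Let $\se,\sh,\sff$ be the standard basis of $\fsl_2$. Let $U$ be the Banach algebra obtained by $p$-adically completing the enveloping algebra of $\fsl_2(\cO_L)$ and inverting $p$. For $n\ge0$, define $U_n$ and $I_n$ by
\[
U_n=\End(\operatorname{Sym}^nL^2),\qquad 0\to I_n\to U\to U_n\to0 .
\]
Each $\tau\in\Sigma$ gives a homomorphism $\Lambda\to U$, sending $\gamma\in K_1$ to $\exp(\log\tau(\gamma))$.
\end{nota}

\subsection{Galois representations and partial Frobenius maps}

Let $\Pi$ be the set of cuspidal representations with $K$-fixed vectors which are cohomological for some $E_k$. We use the following facts.

\begin{thm}[\cite{Harder,Taylor,Skinner,BL,Nek}]\label{thm:known}
\leavevmode
\begin{enumerate}
\item[(a)] Over $\Qbar_p$, the image of $H_c^d(Y,E_k)\to H^d(Y,E_k)$ is the sum of the \emph{cuspidal part} $\bigoplus_\pi V(\pi)\otimes\pi_f^K$ and, only if $k=0$, contributions of one-dimensional automorphic representations. Here $\pi\in\Pi$ has weight $k$ and $\dim V(\pi)=2^d$. The cuspidal part is a Hecke direct summand of both groups.
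\item[(b)] For $\pi\in\Pi$ there is an irreducible representation $\rho_\pi\colon G_F\to\GL_2(\Qbar_p)$ in which geometric Frobenius at $\fl$ has characteristic polynomial $X^2-T_\fl(\pi)X+N(\fl)S_\fl(\pi)$. It is de Rham above $p$, and the filtration of $D_\sigma$ jumps at $m_\sigma$ and $m_\sigma+k_\sigma+1$.
\item[(c)] There is a $G_\Q$-isomorphism $V(\pi)\simeq\As(\pi)$.
\end{enumerate}
\end{thm}

Explicitly, $\As(\pi)|_{G'}=\bigotimes_\sigma\rho_\sigma$, where $\rho_\sigma(\gamma)=\rho_\pi(\tilde\sigma^{-1}\gamma\tilde\sigma)$ for a fixed extension $\tilde\sigma\in G_\Q$ of $\sigma$.

\begin{defn}
A \emph{Frobenius element} is a geometric Frobenius $g\in G'$ at a specified place of $\Qbar$, lying over a prime $\ell$ which splits completely in $F$ and is prime to $p$ and the level. The place determines primes $\fl_\sigma\mid\ell$ for $\sigma\in\Sigma$. It also identifies the cohomology of $Y$ with that of its geometric special fibre $Y_0$ at $\ell$. Dividing an abelian scheme by the $\fl_\sigma$-part of the kernel of Frobenius gives an endomorphism of $Y_0$ and of its covers of $p$-power level. Let $\Phi_{g,\sigma}$ be the resulting operator on $H^n(Y,W)$ and $H^n_c(Y,W)$.
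\end{defn}

\begin{thm}[{\cite[Appendix]{Nek}; see also \cite[\S4.6]{TX}}]\label{thm:frob}
The operators $\Phi_{g,\sigma}$ for $\sigma\in\Sigma$ commute with each other and with $\bH$. Their product is $g$, and
\begin{equation}\label{eq:ES}
\Phi_{g,\sigma}^2-T_{\fl_\sigma}\Phi_{g,\sigma}+\ell S_{\fl_\sigma}=0 .
\end{equation}
The divisor $Z_\sigma\subset Y_0$ where the $\fl_\sigma$-divisible group is supersingular is preserved by all the partial Frobenius maps, and $\Phi_{g,\sigma}^2=S_{\fl_\sigma}$ on it.
\end{thm}

These are identities of correspondences, so they hold for all coefficients. Indeed, the reduction of $T_{\fl_\sigma}$ is the sum of the graph of the partial Frobenius and a central twist of its transpose. On $Z_\sigma$, the $\fl_\sigma$-part of the kernel of the square of Frobenius is the full $\fl_\sigma$-torsion.

\subsection{Partial Hodge filtrations}

\begin{nota}
Let $X$ be a smooth projective toroidal compactification of $Y_L$, and let $\Omega^\bullet$ be its logarithmic de Rham complex. Let $\cV_\sigma$ be the canonical extension of the $\sigma$-part of the first de Rham cohomology of the universal abelian scheme. The bundle associated with $E_k$ is
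\[
\cE_k=\bigotimes_\sigma\cE_\sigma,\qquad \cE_\sigma=\operatorname{Sym}^{k_\sigma}\cV_\sigma\otimes(\det\cV_\sigma)^{m_\sigma}.
\]
The Kodaira--Spencer isomorphism gives $\Omega^1=\bigoplus_\sigma\Omega_\sigma$, where the Higgs field of $\cV_\sigma$ is an isomorphism $\gr^1\cV_\sigma\to\gr^0\cV_\sigma\otimes\Omega_\sigma$. Integrability gives $d\Omega_\sigma\subset\Omega_\sigma\wedge\Omega^1$.
\end{nota}

\begin{rmk}
As usual, the individual factors $E_\sigma$ and $\cE_\sigma$ define sheaves only on a moduli scheme covering $Y$, and their tensor product descends; see \cite[\S2]{TX}. We separate the factors only in local constructions on this cover. These constructions are canonical, so the resulting maps of tensor products descend.
\end{rmk}

\begin{defn}
Let $\Fil_\tau\cE_k$ be induced by the Hodge filtration of $\cE_\tau$. Extend it to the de Rham complex $\DR(\cE_k)$ by giving $\Omega_\tau$ degree $1$ and the other $\Omega_\sigma$ degree $0$. The images of the groups $H^d(X,\Fil_\tau^j\DR(\cE_k))$ define the \emph{partial Hodge filtration} on de Rham cohomology, and hence on $D(\pi)$.
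\end{defn}

These $d$ filtrations are locally split by a multigrading, and their total filtration is the Hodge filtration $\Fil^\bullet$. The multigraded complex is the tensor product of the complexes $\gr\cE_\sigma\to\gr\cE_\sigma\otimes\Omega_\sigma$. The latter has cohomology only in the filtration degrees $m_\sigma$ and $m_\sigma+k_\sigma+1$. Passing to the BGG complex gives the definition used in \cite[\S3]{LZ}.

\begin{lem}\label{lem:large}
The jumps of $\Fil_\tau D(\pi)$ lie in $\{m_\tau,m_\tau+k_\tau+1\}$. If $k_\tau+1>\sum_{\sigma\ne\tau}(k_\sigma+1)$, then every $G_\Q$-isomorphism $\psi$ satisfies \eqref{eq:main} for this $\tau$.
\end{lem}
\begin{proof}
For any other $j$, the complex $\gr^j_\tau\DR(\cE_k)$ is filtered by acyclic complexes. This proves the first claim. Put $N=\sum_\sigma m_\sigma+k_\tau+1$. Under the stated inequality, the subcomplexes $\Fil_\tau^{m_\tau+1}$ and $\Fil^N$ contain the same nonacyclic multigraded pieces, so both are quasi-isomorphic to their intersection. Hence $\Fil_\tau^{m_\tau+1}D(\pi)=\Fil^ND(\pi)$. The same equality holds in $\bigotimes D_\sigma$, and $\psi_\dR$ respects $\Fil^N$.
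\end{proof}

\section{Period sheaves and d\'ecalage}

This section collects the results from $p$-adic Hodge theory that we need, together with one exactness property of d\'ecalage.

\subsection{Period sheaves}

Let $\nu$ be the projection from the pro-Kummer \'etale site of the log adic space $X_C$ to its Kummer \'etale site. Let $\hO$, $\bB^+$ and $\cO\bB$ be the completed structure sheaf, the positive de Rham period sheaf, and the logarithmic structural de Rham period sheaf. We trivialize Tate twists using $t$. The next statement follows from the Poincar\'e lemma and the calculation of $R\nu_*\cO\bB$.

\begin{thm}[{\cite[\S\S6--7]{Scholze}, \cite[\S\S2--3]{DLLZ2}}]\label{thm:period}
Let $\cE$ be a tensor product of bundles $\cE_\sigma$ or $\cV_\sigma$, each carrying either its Hodge filtration or the trivial filtration. Put
\[
\cN=\Fil^0(\cE\cotimes B),\qquad \bM=\Fil^0(\cE\otimes\cO\bB)^{\nabla=0}.
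\]
Then $\bM$ is a locally free $\bB^+$-module, compatible with tensor products. There are isomorphisms, compatible with cup products,
\begin{align*}
R\nu_*\bM&\simeq[\,\cN\to t^{-1}\cN\otimes\Omega^1\to t^{-2}\cN\otimes\Omega^2\to\cdots],\\
R\nu_*(\bM/t)&\simeq(\gr\cE\otimes\Omega^\bullet,\gr\nabla).
\end{align*}
The Higgs subbundles $\bigoplus_{i\le j}\gr^i\cE$ correspond to a filtration of $\bM/t$ with graded pieces $\gr^j\cE\otimes\hO$. If all the filtrations are Hodge filtrations, then $\bM=E\otimes\bB^+$ for the corresponding \'etale local system $E$.
\end{thm}

\begin{thm}[{\cite[Theorems 4.6.1 and 6.2.1]{DLLZ1}}]\label{thm:primitive}
A finite local system on $Y_C$ extends to the Kummer \'etale site of $X_C$, with the same cohomology. For an $\mathbb{F}_p$-local system $W$, the map $H^n(X_C,W)\otimes\cO_C/p\to H^n(X_C,W\otimes\cO^+/p)$ is an almost isomorphism.
\end{thm}

Now let $W$ be a Banach coefficient module such that $K_1$ preserves the unit ball $W^\circ$ and acts on each $W^\circ/p^r$ through a finite quotient. Then $W^\circ/p^r$ is a filtered union of finite coefficient modules. Apply Theorem~\ref{thm:primitive} to these by d\'evissage, take derived limits in $r$, invert $p$, and take the limit over powers of $t$. This gives
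\begin{equation}\label{eq:primitive}
\begin{aligned}
H^n(X_C,W\cotimes\hO)&=H^n(Y,W\cotimes C),\\
H^n(X_C,W\cotimes\bB^+)&=H^n(Y,W\cotimes B^+),
\end{aligned}
\end{equation}
naturally in $W$. For $W=E_k$, the de Rham comparison isomorphism is obtained from \eqref{eq:primitive} and Theorem~\ref{thm:period} by inverting $t$.

\begin{rmk}\label{rmk:hecke}
From now on, cohomology of $X_C$ means the direct limit over all choices of $X$. This does not change the groups in \eqref{eq:primitive} or de Rham cohomology. Our complexes will be functorial for pullback and compatible with restriction to Kummer \'etale covers. After refining the target, one leg of a Hecke correspondence can be taken to be finite Kummer \'etale, so it has a trace map for every complex. Thus $T_\fl$ and $S_\fl^{\pm1}$ act on the direct limits, compatibly with the exact sequences below. We will only need the action of one fixed polynomial expression in these operators.
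\end{rmk}

\subsection{D\'ecalage}

\begin{defn}
For a complex $M$ of $t$-torsion-free sheaves of $B^+$-modules, put
\[
(\eta M)^i=\{x\in t^iM^i: dx\in t^{i+1}M^{i+1}\}.
\]
By \cite[\S6]{BMS}, this preserves quasi-isomorphisms. Division by $t^i$ gives a surjection from $\eta M$ to the complex $H^\bullet(M/t)$ of cohomology sheaves with its Bockstein differential $\beta$. The induced map
\begin{equation}\label{eq:bock}
(\eta M)/t\longrightarrow (H^\bullet(M/t),\beta)
\end{equation}
is a quasi-isomorphism \cite[Proposition~6.12]{BMS}. For a subcomplex $Z\subset H^\bullet(M/t)$, let $\eta(M,Z)$ be the kernel of the surjection $\eta M\to H^\bullet(M/t)/Z$. This construction also preserves quasi-isomorphisms.
\end{defn}

\begin{lem}\label{lem:eta}
Let $0\to M'\to M\to M''\to0$ be an exact sequence of such complexes, and let $Z$ be the image of $H^\bullet(M/t)$ in $H^\bullet(M''/t)$. Then
\[
0\to\eta M'\to\eta M\to\eta(M'',Z)\to0
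\]
is exact.
\end{lem}
\begin{proof}
Since $M''$ is $t$-torsion-free, we have $M'\cap\eta M=\eta M'$. Let $t^ix''$ be a section of $\eta(M'',Z)^i$. Locally there is $x\in M^i$ with $dx\in tM^{i+1}$ whose image $\bar x$ satisfies $x''=\bar x+dy''+tz''$ for some $y'',z''$. Choose local lifts $y,z$ of these. Then $t^i(x+dy+tz)$ lies in $\eta M$ and lifts $t^ix''$.
\end{proof}

\section{Cohomology outside the middle degree}

We next find Hecke operators whose inversion makes the middle cohomology an exact functor of the coefficients. The use of an affine stratum at an auxiliary prime is familiar from \cite{Boyer,CT}. For related results on completed cohomology, see \cite{JP,Pan2}.

\subsection{An auxiliary prime}

Fix a Frobenius element $g$ above a prime $\ell$, and put
\[
\xi_0=\prod_{\fl\mid\ell}\bigl(T_\fl^2-(\ell+1)^2S_\fl\bigr)^d\in\bH .
\]
A factor vanishes on an unramified representation exactly when the ratio of its Satake parameters is $\ell^{\pm1}$. Thus $\xi_0$ vanishes on one-dimensional representations. Since cuspidal representations are generic, $\xi_0(\pi)\ne0$ for all $\pi\in\Pi$.

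\begin{prop}\label{prop:vanish}
For every coefficient module $W$, the operator $\xi_0$ kills $H^n(Y,W)$ for $n<d$ and $H^n_c(Y,W)$ for $n>d$. In particular, it kills the kernel of the map on $H^d$ induced by an injection, and the cokernel of the map on $H_c^d$ induced by a surjection.
\end{prop}
\begin{proof}
By Remark~\ref{rmk:natural}, we may assume that $W$ is finite. Let $j\colon Y_0\to Y_0^*$ be the minimal compactification and put $Z=\bigcup Z_\sigma$. This is the zero locus of the Hasse invariant, so $Y_0^*\setminus Z$ is affine. By Artin vanishing and duality, $H^n_c(Y_0^*\setminus Z,Rj_*W)=0$ for $n<d$. Hence $H^n(Y,W)$ injects into $H^n(Z,W)$ in this range.

The operator $\prod_\sigma(\Phi_{g,\sigma}^2-S_{\fl_\sigma})$ kills the cohomology of every intersection of one or more of the $Z_\sigma$. By the Mayer--Vietoris spectral sequence, its $d$-th power kills $H^n(Z,W)$. Omitting subscripts, \eqref{eq:ES} gives
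\[
(\Phi^2-S)\bigl((T-\Phi)^2-S\bigr)=S\bigl((\ell+1)^2S-T^2\bigr).
\]
This proves the claim for $n<d$. The claim for $n>d$ follows by Poincar\'e duality, under which $T$ and $S$ are adjoint to $TS^{-1}$ and $S^{-1}$.
\end{proof}

\subsection{The boundary}

Fix $\tau\in\Sigma$ and the weights $k'=(k_\sigma)_{\sigma\ne\tau}$, and put $E'=\bigotimes_{\sigma\ne\tau}E_\sigma$. For a left $U$-module $W$, we let $K_1$ act on $W$ through $\tau$ and diagonally on $W\otimes E'$. Let $\partial Y$ be the Borel--Serre boundary.

\begin{prop}\label{prop:boundary}
Given $\pi\in\Pi$, there is $\xi_1\in\bH$ with $\xi_1(\pi)\ne0$ which kills $H^*(\partial Y,W\otimes E')$ for every $U$-module $W$.
\end{prop}
\begin{proof}
We use the standard description of boundary cohomology \cite[\S2]{Harder}, \cite[\S3]{NT}. It has an $\bH$-stable filtration, of length bounded independently of $W$, by subquotients of groups
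\[
H^i\bigl(Y_T,H^j(N_0,W\otimes E')\bigr).
\]
Here $Y_T$ is a locally symmetric space for the diagonal torus $T$, and $N_0\subset K_1$ is a lattice of upper unipotent matrices; both come from a finite list. The coefficients may be conjugated by an element of $\GL_2(\cO_F\otimes\Z_p)$, which preserves our hypotheses. The algebra $\bH$ acts through the Satake homomorphism to the group algebra of translations of $Y_T$.

For $\gamma\in N_0$, the operators $\gamma-1$ and $\log\gamma$ differ by a commuting unit in $U\otimes\End(E')$. Comparing Koszul complexes identifies $H^j(N_0,W\otimes E')$ with Lie algebra cohomology. By the K\"unneth formula, it is a sum of modules $Q$ on which $\sh$ acts, and on which $\operatorname{diag}(a,a^{-1})\in K_1$ acts as
\[
\chi(a)\exp(\sh\log\tau(a)).
\]
Here $\chi$ belongs to a fixed finite set of algebraic characters.

Suppose that $\gamma\in T(F)$ is totally positive and lies in the level subgroup at the primes dividing $p$ or the level. On $H^i(Y_T,Q)$, translation by the remaining components of $\gamma$ is inverse to the action of $\gamma$ on $Q$. Since $d\ge2$, we may take $\gamma=\operatorname{diag}(u,u^{-1})$ for a unit $u$ of infinite order. The translation is then trivial. Replace $u$ by a power so that $\chi(u)\in1+p^2\cO_L$, and put $b=-\log\chi(u)/\log\tau(u)$. We obtain
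\[
\exp\bigl((\sh-b)\log\tau(u)\bigr)=1\quad\text{on }H^i(Y_T,Q).
\]
The left side minus $1$ is a unit multiple of $\sh-b$, so $\sh$ acts by the scalar $b$.

It follows that every $\gamma$ as above acts by a scalar, through a $p$-adically continuous character from a fixed finite set. The corresponding translations have finite index in the group of all unramified translations, by finiteness of ray class groups. Hence $H^*(\partial Y,W\otimes E')$ is killed by a fixed product of maximal ideals of $\bH[1/p]$. By class field theory, each of these ideals is associated with a sum of two continuous characters of $G_F$. None is the ideal of $\pi$, because $\rho_\pi$ is irreducible.
\end{proof}

\begin{cor}\label{cor:xi}
Put $\xi=\xi_0\xi_1$. Then $\xi(\pi)\ne0$, and $\xi$ kills $H^n(Y,W\otimes E')$ for every $U$-module $W$ and every $n\ne d$. Moreover, for $n\equiv w\pmod2$, it maps $H^d(Y,U_n\otimes E')$ into the cuspidal part, so the $\xi$-power torsion of this group is killed by $\xi^2$.
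\end{cor}
\begin{proof}
Combine the two propositions with the exact sequence for the boundary and Theorem~\ref{thm:known}(a). The action of $\bH$ on the cuspidal part is semisimple.
\end{proof}

\section{Partial Frobenius maps and tensor induction}

In this section we choose the isomorphism $\psi$, by proving the following result.

\begin{thm}\label{thm:psi}
There is a set $\mathcal{R}$ of Frobenius elements with the following properties for every $\pi\in\Pi$.
\begin{enumerate}
\item[(a)] For each $\sigma$, the matrices $\rho_\sigma(g)$ with $g\in\mathcal{R}$ span $\End(\rho_\sigma)$.
\item[(b)] There is a $G_\Q$-isomorphism $\psi_\pi\colon V(\pi)\to\As(\pi)$ which, for all $g\in\mathcal{R}$ and $\sigma\in\Sigma$, carries $\Phi_{g,\sigma}$ to $\rho_\sigma(g)$ acting on the factor indexed by $\sigma$.
\end{enumerate}
\end{thm}

\subsection{Density of generic weights}

For $J\subset\Sigma$, say that a set $\mathcal{X}\subset\Z_{\ge0}^J$ \emph{accumulates} if every element of $(w+2\Z)^J$ is a $p$-adic limit of elements of $\mathcal{X}$ whose coordinates all tend to $+\infty$.

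\begin{lem}\label{lem:rank}
Let $u$ be a nonzero element of $U^{\cotimes J}\cotimes C$, and suppose that $\mathcal{X}$ accumulates. Then the rank of $u$ on $\bigotimes_{\sigma\in J}\operatorname{Sym}^{k_\sigma}C^2$ is unbounded for $k\in\mathcal{X}$.
\end{lem}
\begin{proof}
We use multi-index notation. Write $u=\sum_{a,b}\sff^aP_{a,b}(\sh)\se^b$, where the $P_{a,b}$ lie in a Tate algebra and tend to zero. Use the basis $v_j=\sff^jv_0$, for $0\le j\le k$, where $v_0$ is a highest weight vector. The coefficient of $v_{j+n}$ in $uv_j$ is
\[
A_n(k,j)=\sum_{a-b=n}P_{a,b}(k-2j+2b)\prod_{\sigma\in J}\prod_{i=0}^{b_\sigma-1}(j_\sigma-i)(k_\sigma-j_\sigma+i+1).
\]
The $A_n$ lie in the Tate algebra in $k$ and $j$, and tend to zero as $|n|\to\infty$.

Choose $(a,b)$ with $P_{a,b}\ne0$ and $b$ minimal, and put $n=a-b$. Then $A_n(k,b)$ is the product of $P_{a,b}(k)$ and a nonzero polynomial. We may therefore choose $k_0\in(w+2\Z)^J$ with $\delta=|A_n(k_0,b)|>0$.

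Given $r$, choose large $j_1,\dots,j_r$ which are $p$-adically close to $b$ and so far apart that $\|A_{n+j_x-j_y}\|<\delta$ for $x\ne y$. Then choose $k\in\mathcal{X}$ which is $p$-adically close to $k_0$ and larger than all $j_x$ and $j_x+n$. The submatrix with rows $j_x+n$ and columns $j_y$ has diagonal entries of absolute value $\delta$ and strictly smaller entries elsewhere. It is therefore invertible.
\end{proof}

Call a weight \emph{generic} if the $2^d$ sums $\sum_{\sigma\in J}(k_\sigma+1)$, for $J\subset\Sigma$, are distinct. The generic weights accumulate, and they are nonzero. Let $\Pi^\circ\subset\Pi$ consist of the representations of generic weight without complex multiplication.

\begin{nota}
Let $\bT$ be the closure of the image of $\bH$ in $\prod_{\pi\in\Pi}\Qbar_p$. By the Chebotarev density theorem, it contains $(\tr\rho_\pi(\gamma))_\pi$ for every $\gamma\in G_F$. The maps $\Lambda\to\End(E_k)=E_k\otimes E_k^\vee$ induce a map
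\[
H^d_c(Y,\Lambda)\longrightarrow\prod_{\pi\in\Pi}V(\pi)\otimes\pi_f^K\otimes E_{k(\pi)}^\vee .
\]
Let $P$ be its image. This is a finitely generated right $\Lambda$-module, stable under $G_\Q$ and all $\Phi_{g,\sigma}$. It is compact and $\bH$-stable, so it is $\bT$-stable. By Proposition~\ref{prop:vanish}, its image in each factor spans that factor.
\end{nota}

\begin{lem}\label{lem:dense}
An element of $P$ which vanishes at every $\pi\in\Pi^\circ$ is zero.
\end{lem}
\begin{proof}
Let $Q=\prod_k\End(E_k)$, with $k$ running over generic weights, and let $Q_0\subset Q$ be the ideal of sequences of bounded rank. The map $\Lambda\to U^{\cotimes\Sigma}$ is injective, because polynomial functions are dense in the continuous functions on $K_1$. By Lemma~\ref{lem:rank}, the map $\Lambda\to Q/Q_0$ is also injective.

The part of $H^d(Y,E_k)$ with complex multiplication has dimension bounded independently of $k$. Indeed, the level bounds both the quadratic extension and the conductor of the inducing character, and the weight leaves at most $2^d$ infinity types. The dimensions of the spaces $\pi_f^K$ are bounded in terms of $K$.

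Let $x\in H_c^d(Y,\Lambda)$ represent the given element, and let $\bar x$ be its image in $H^d(Y,\Lambda)$. For generic $k$, the image of $\bar x$ in $H^d(Y,E_k)\otimes E_k^\vee$ is cuspidal and has complex multiplication. It is thus a sum of a bounded number of pure tensors, and can be represented by a cocycle whose coordinates have bounded rank. Hence $\bar x$ maps to zero in $H^d(Y,Q/Q_0)$. Proposition~\ref{prop:vanish} gives $\xi_0\bar x=0$, so all cuspidal components of $x$ vanish.
\end{proof}

\begin{lem}\label{lem:test}
There are $\pi_1,\dots,\pi_r\in\Pi^\circ$ such that every $\Delta\in\bT$ which is nonzero at all of them acts injectively on $P$.
\end{lem}
\begin{proof}
As a module with commuting actions of $\bT$ and $\Lambda$, the module $P$ is noetherian. It therefore contains an essential direct sum $P_1\oplus\dots\oplus P_r$ of nonzero uniform submodules. (Recall that a module is uniform if any two nonzero submodules meet.) By Lemma~\ref{lem:dense}, choose $\pi_i\in\Pi^\circ$ at which $P_i$ is nonzero.

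If $\Delta$ has a kernel on $P$, then it has one on some $P_i$. For large $n$, the kernel and image of $\Delta^n$ on $P_i$ meet trivially, by the ascending chain condition. Uniformity gives $\Delta^nP_i=0$, and so $\Delta(\pi_i)=0$.
\end{proof}

\subsection{Completion of the proof}

For a Frobenius element $g$, let $\Delta_g\in\bT$ be the element whose value at $\pi$ is the discriminant of the characteristic polynomial of $g$ on $\As(\pi)$. Let $\mathcal{R}$ be the set of $g$ for which $\Delta_g(\pi_i)\ne0$ for $i=1,\dots,r$.

\begin{proof}[Proof of Theorem~\ref{thm:psi}]
We first show that $\mathcal{R}$ is dense in $G'$. For $\pi\in\Pi^\circ$, consider the identity component of the Zariski closure of the image of $G'$ in $\PGL_2^\Sigma$. It surjects onto each factor, since $\pi$ does not have complex multiplication. It contains the Hodge--Tate cocharacter, whose weights on $\As(\pi)$ are distinct, so no two factors can be linked by an isomorphism. By Goursat's lemma, it is the whole product. Hence the elements with distinct eigenvalues on $\As(\pi)$ form a dense open subset of $G'$. Intersect these subsets for $\pi_1,\dots,\pi_r$ and apply the Chebotarev density theorem.

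For every $\pi\in\Pi$, the restriction $\rho_\pi|_{G'}$ is irreducible. Otherwise it would be a sum of two conjugate de Rham characters of a totally real field. Such characters have the same parallel Hodge--Tate weight, contradicting Theorem~\ref{thm:known}(b). This proves (a).

Let $\mathcal{F}$ be the monoid freely generated by the elements of $G_\Q$ and the symbols $\Phi_{g,\sigma}$ for $g\in\mathcal{R}$. It acts on $P$ and on each $V(\pi)$. Let it act on $\As(\pi)$ by the formula in (b). The trace of $s\in\mathcal{F}$ on $\As(\pi)$ is a product of traces of elements of $G_F$ on $\rho_\pi$, so it defines an element $\tr(s)\in\bT$.

Suppose that $\Delta_g(\pi)\ne0$. Then every $G_\Q$-isomorphism $V(\pi)\simeq\As(\pi)$ respects the symbols $\Phi_{g,\sigma}$. Indeed, the operators $\Phi_{g,\sigma}$ preserve the eigenlines of $g$. On each line they act by roots of the polynomials \eqref{eq:ES}, and the product of these roots is the eigenvalue of $g$. Since the $2^d$ products are distinct, this determines the roots.

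Now fix $\pi_0\in\Pi$. By (a), there are $s_1,\dots,s_{4^d}\in\mathcal{F}$ giving a basis of $\End(\As(\pi_0))$. Then $\delta=\det(\tr(s_is_j))\in\bT$ is nonzero at $\pi_0$. For $s\in\mathcal{F}$, Cramer's rule supplies $c_i(s)\in\bT$ such that
\[
R_s=\delta\Bigl(\delta s-\sum_ic_i(s)s_i\Bigr)
\]
kills $\As(\pi)$ for every $\pi$. Let $\Delta$ be the product of the $\Delta_g$ for the finitely many $g$ whose symbols occur in $R_s$. By the preceding paragraph, $\Delta R_s$ kills every $V(\pi)$, and hence kills $P$. By Lemma~\ref{lem:test}, $R_s$ kills $P$, so it kills $V(\pi_0)$.

Consequently, the linear map $\End(\As(\pi_0))\to\End(V(\pi_0))$ sending each $s_i$ to $s_i$ sends every $s\in\mathcal{F}$ to $s$. It is therefore a unital homomorphism between matrix algebras of the same size. Such a homomorphism is induced by an isomorphism of the underlying spaces, which proves (b).
\end{proof}

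\section{Interpolation of the partial Hodge lattice}

Fix $\tau$, $k'$ and $\xi$ as in Corollary~\ref{cor:xi}. In this section, the index $n$ of $U_n$ and $I_n$ runs over nonnegative integers congruent to $w$ modulo $2$. For $W=U$, $I_n$ or $U_n$, put
\[
\cH(W)=H^d\bigl(Y,(W\cotimes B^+)\otimes E'\bigr)[1/\xi t].
\]
The module $U_n\otimes E'$ is a sum of copies of $E_{(n,k')}$. Thus $\cH(U_n)$ is a sum of copies of the spaces $V(\pi')\otimes B$, where $\pi'\in\Pi$ has weight $(n,k')$ and $\xi(\pi')\ne0$. Let $\fL_n\subset\cH(U_n)$ be the corresponding sum of the lattices $\fL_\tau(\pi')$. Our goal is the following statement.

\begin{thm}\label{thm:interp}
There is a $B^+$-submodule $\fL\subset\cH(U)$ with these properties.
\begin{enumerate}
\item[(a)] For every $n$, the image of $\fL$ in $\cH(U_n)$ is $\fL_n$.
\item[(b)] An element of $\cH(U)$ which maps into $\fL_n$ for all sufficiently large $n$ belongs to $\fL$.
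\end{enumerate}
\end{thm}

\begin{nota}
Put $\cE'=\bigotimes_{\sigma\ne\tau}\cE_\sigma$ and $\Omega'^{\,a}=\bigwedge^a\bigoplus_{\sigma\ne\tau}\Omega_\sigma$. Let $\bM'$ be the $\bB^+$-module associated by Theorem~\ref{thm:period} with $\cE'$ and its \emph{trivial} filtration. It is commensurable with $E'\otimes\bB^+$, and $\bM'/t=\cE'\otimes\hO$. Put
\[
M(W)=R\nu_*(W\cotimes\bM'),\qquad\text{so that}\qquad M(W)/t\simeq R\nu_*(W\cotimes\hO)\otimes\cE'.
\]
Using Godement resolutions, we regard $M(W)$ as a complex of $t$-torsion-free sheaves in nonnegative degrees. The sequence $0\to M(I_n)\to M(U)\to M(U_n)\to0$ is then exact.
\end{nota}

\subsection{A local calculation}

The next lemma is a special case of the calculations in \cite{Pan1,RC}. We include a proof in order to keep track of the action of $\Omega^\bullet=R^\bullet\nu_*\hO$ by cup product.

\begin{lem}\label{lem:local}
\leavevmode
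\begin{enumerate}
\item[(a)] Let $W=U$ or $I_n$, and put $\cG(W)=R^1\nu_*(W\cotimes\hO)$. Then $\nu_*(W\cotimes\hO)=0$, cup product with $\Omega_\tau$ kills $\cG(W)$, and cup product gives isomorphisms
\[
\cG(W)\otimes\Omega'^{\,a}\simeq R^{a+1}\nu_*(W\cotimes\hO).
\]
\item[(b)] Compute $R^a\nu_*(U_n\otimes\hO)$ by the Higgs complex of Theorem~\ref{thm:period}. Then the image of $R^a\nu_*(U\cotimes\hO)$ consists of the classes of forms with values in $\Omega_\tau\wedge\Omega'^{\,a-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
We may check the statements on stalks. Take an affinoid neighborhood $O$ with a toric chart $T_1,\dots,T_d$. Let $O_\infty$ be obtained by extracting all roots of the coordinates, and let $\Gamma\simeq\widehat{\Z}^d$ be its Galois group. Choose a symplectic basis of $\gr\cV_\tau$ in which the Higgs field is $\se\otimes\kappa$. Here $\kappa=\sum c_i\,d\log T_i$ generates $\Omega_\tau$. For $\gamma\in\Gamma$ with image $(a_i)\in\Z_p^d$, put $c(\gamma)=\sum a_ic_i$.

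Over $O_\infty$, the sheaf $\gr^0\cO\bB$ is a polynomial ring over $\hO$, and $\Gamma$ translates its variables. Set these variables to zero in the comparison isomorphism for $\cV_\tau$, as in \cite[\S2]{LiuZhu}. This identifies the standard local system at $\tau$, tensored with $\hO$, with $\gr\cV_\tau\otimes\hO$. With a suitable choice of signs for the generators of $\Gamma$, the element $\gamma$ acts by $\exp(c(\gamma)\se)\otimes\gamma$.

On the $K_1$-cover $\widetilde O$ of $O_\infty$, this identification is a matrix $q\in\SL_2(\hO(\widetilde O))$. Functions from finite levels are dense in $\hO(\widetilde O)$. We may therefore write $q=q_0q_1$, where $q_0$ has entries in the ring of a finite Kummer \'etale cover $O'$ of $O$, and $q_1\in\SL_2(\hO^+(\widetilde O))$ is congruent to $1$ modulo $p^c$. After extracting more roots of the coordinates, $O'$ has a toric chart, with tower $O'_\infty$ and Galois group $\Gamma'\subset\Gamma$. The matrix $q_1$ acts on $W\cotimes\hO(\widetilde O)$ through $\exp(\log q_1)$ for each of $W=U,I_n,U_n$. It gives an isomorphism, natural in $W$,
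\[
(W\cotimes\hO)(O'_\infty)\simeq W\cotimes\hO(O'_\infty),
\]
under which $\gamma\in\Gamma'$ acts by $\exp(c(\gamma)x)\otimes\gamma$. Here $x=q_0^{-1}\se q_0$ is a nowhere vanishing element of $\fsl_2(\cO(O'))$.

Since $O'_\infty$ is log affinoid perfectoid, the cohomology over $O'$ is the continuous $\Gamma'$-cohomology of this module. Move up the tower until $\exp(c(\gamma)x)\equiv1\pmod{p^2}$ for all $\gamma\in\Gamma'$. The ring $\hO(O'_\infty)$ is a completed direct sum of character spaces for $\Gamma'$. If $\zeta$ is a nontrivial character, then $|\zeta(\gamma)-1|\ge|p|^{1/(p-1)}$ for some generator $\gamma$. Hence $\gamma-1$ is invertible on the corresponding summand, with uniformly bounded inverse. Only the trivial character contributes to cohomology.

On $W\cotimes\cO(O')$, the operators $\gamma-1$ and $\log\gamma=c(\gamma)x$ differ by commuting units. Thus group cohomology agrees with Lie algebra cohomology, compatibly with cup products. It is computed by
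\begin{equation}\label{eq:koszul}
\bigl(W\cotimes\Omega^\bullet(O'),\ x\otimes(\kappa\wedge-)\bigr).
\end{equation}
For $W=U_n$, this is the Higgs complex of Theorem~\ref{thm:period}, written in the frame $q_0$. The calculation remains valid after rational localizations and finite \'etale covers of $O'$, provided that we move further up the tower. It therefore computes the stalks.

The algebra $U\cotimes C$ is a domain, because its reduction is the enveloping algebra of $\fsl_2$ over a field. Evaluating at points of $O'$ shows that $x$ is injective on $W\cotimes\cO(O')$ for $W=U$ or $I_n$. In these cases the cohomology of \eqref{eq:koszul} in degree $a$ is $\coker(x)\otimes\kappa\wedge\Omega'^{\,a-1}$. This proves (a). Part (b) follows because $U\to U_n$ is surjective.
\end{proof}

\subsection{Reduction modulo $t$}

\begin{prop}\label{prop:graded}
For $W=U$ or $I_n$, the Bockstein complex $H^\bullet(M(W)/t)$ has a finite filtration whose associated graded complex is isomorphic to
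\[
R\nu_*\bigl((W\otimes E')\cotimes\hO\bigr)
\]
in the derived category. The filtration and the isomorphism are natural in $W$ and compatible with pullback.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:local}, the term of degree $a+1$ is $\cG(W)\otimes\cE'\otimes\Omega'^{\,a}$. Define its $j$-th filtration step to be
\[
\cG(W)\otimes\Fil^{j-a}\cE'\otimes\Omega'^{\,a},
\]
using the Hodge filtration of $\cE'$. By Theorem~\ref{thm:period}, the Bockstein complex of $R\nu_*\bM'$ is $\DR(\cE')$. The Leibniz rule therefore gives
\[
\beta(y\cup e)=\beta(y)\cup e-y\cup\nabla e
\]
for sections $y$ of $\cG(W)$ and $e$ of $\cE'\otimes\Omega'^{\,a}$. Here $\beta(y)\in\cG(W)\otimes\Omega'^{\,1}$ is the Bockstein for $W\cotimes\bB^+$. The first term raises the filtration by one. The second preserves it, and induces the Higgs field $\theta'=\gr\nabla$ of $\cE'$, which has values in $\Omega'^{\,1}$. The graded complex is thus
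\[
\cG(W)[-1]\otimes(\gr\cE'\otimes\Omega'^{\,\bullet},\theta').
\]

The first factor maps to $R\nu_*(W\cotimes\hO)$ as its lowest cohomology sheaf. The second is a subcomplex of $(\gr\cE'\otimes\Omega^\bullet,\theta')\simeq R\nu_*(E'\otimes\hO)$. Cup product now gives a map to $R\nu_*((W\otimes E')\cotimes\hO)$. Filter both sides by the Higgs subbundles of $\gr\cE'$ described in Theorem~\ref{thm:period}. On the graded pieces, the map is a quasi-isomorphism by Lemma~\ref{lem:local}(a).
\end{proof}

For $W=U$ or $I_n$, put $A^i(W)=H^i(X_C,\eta M(W))[1/\xi]$, with the convention of Remark~\ref{rmk:hecke}.

\begin{cor}\label{cor:A}
We have $A^i(W)=0$ for $i\ne d$. The module $A^d(W)$ is $t$-torsion-free, and $A^d(W)[1/t]=\cH(W)$. Moreover, $A^d(W)/t$ has a finite filtration, natural in $W$, with
\[
\gr\bigl(A^d(W)/t\bigr)=H^d\bigl(Y,(W\cotimes C)\otimes E'\bigr)[1/\xi].
\]
\end{cor}
\begin{proof}
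By \eqref{eq:bock}, Proposition~\ref{prop:graded} and \eqref{eq:primitive}, there is a spectral sequence converging to $H^*(X_C,\eta M(W)/t)$ whose first page in total degree $i$ is $H^i(Y,(W\cotimes C)\otimes E')$. After inverting $\xi$, this is zero unless $i=d$. Hence $t$ is surjective on $A^i(W)$ for $i\ne d$ and injective on $A^d(W)$.

The quotient $M(W)/\eta M(W)$ is killed by $t^{i+1}$ in degree $i$, and $\bM'$ is commensurable with $E'\otimes\bB^+$. Thus $A^i(W)$ agrees with $H^i(Y,(W\cotimes B^+)\otimes E')[1/\xi]$ up to modules killed by a fixed power of $t$. This identifies $A^d(W)[1/t]$. For $i\ne d$, it shows that a power of $t$ kills $A^i(W)$; since $t$ is surjective, this module is zero. The spectral sequence now gives the description of $A^d(W)/t$.
\end{proof}

\subsection{Specialization}

By Lemma~\ref{lem:eta}, there is an exact sequence
\begin{equation}\label{eq:triangle}
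0\to\eta M(I_n)\to\eta M(U)\to \mathcal{P}_n\to0,
\end{equation}
where $\mathcal{P}_n=\eta(M(U_n),Z)$ and $Z$ is the image of $H^\bullet(M(U)/t)$.

\begin{prop}\label{prop:special}
The image of $H^d(X_C,\mathcal{P}_n)[1/\xi]$ in $\cH(U_n)$ is $t\fL_n$.
\end{prop}
\begin{proof}
Let $\cE$ be the sum of copies of $\cE_{(n,k')}$ associated with $U_n\otimes E'$, and put $\cN=\Fil_\tau^0(\cE\cotimes B)$. By Theorem~\ref{thm:period}, we may represent $M(U_n)$ by the complex with terms $t^{-i}\cN\otimes\Omega^i$. Its reduction modulo $t$ is the Higgs complex of $\gr_\tau\cE$, whose differential takes values in forms divisible by $\Omega_\tau$. By Lemma~\ref{lem:local}(b), the cocycles with class in $Z$ are exactly the forms divisible by $\Omega_\tau$. In this model we therefore have
\[
\mathcal{P}_n^i=\bigl(t\cN\otimes\Omega'^{\,i}\bigr)\oplus\bigl(\cN\otimes\Omega_\tau\wedge\Omega'^{\,i-1}\bigr).
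\]
Equivalently,
\[
\mathcal{P}_n=\sum_j\Fil_\tau^j\DR(\cE)\cotimes t^{1-j}B^+ .
\]

Put $D=H^d(X,\DR(\cE))$. The image of $H^d(X_C,\mathcal{P}_n)$ in $D\otimes B$ contains each $\Fil_\tau^jD\otimes t^{1-j}B^+$. Conversely, $\mathcal{P}_n$ maps to $(\DR(\cE)/\Fil_\tau^{j+1})\cotimes t^{1-j}B^+$, and $D/\Fil_\tau^{j+1}D$ injects into the cohomology of $\DR(\cE)/\Fil_\tau^{j+1}$. Hence the image projects into $(D/\Fil_\tau^{j+1}D)\otimes t^{1-j}B^+$ for every $j$. After splitting the filtration of $D$, these two statements show that the image is $\sum_j\Fil_\tau^jD\otimes t^{1-j}B^+$. It remains to invert $\xi$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:interp}]
Put $\fL=t^{-1}A^d(U)\subset\cH(U)$. Since $A^{d+1}(I_n)=0$, the sequence \eqref{eq:triangle} gives an exact sequence
\[
A^d(I_n)\to A^d(U)\to H^d(X_C,\mathcal{P}_n)[1/\xi]\to0 .
\]
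Together with Proposition~\ref{prop:special}, this proves (a).

By Proposition~\ref{prop:vanish} and Corollary~\ref{cor:A}, the map $A^d(I_n)/t\to A^d(U)/t$ is injective on graded pieces. It is therefore injective and strict for the filtrations. As $A^d(U)$ is $t$-torsion-free, so is the cokernel in the displayed sequence. This cokernel thus equals $t\fL_n$, and we obtain an exact sequence
\[
0\to A^d(I_n)/t\to A^d(U)/t\to t\fL_n/t^2\fL_n\to0 .
\]

We claim that, for every $n_0$, the map $\fL/t\to\prod_{n\ge n_0}\fL_n/t$ is injective. Otherwise there is a nonzero element of $A^d(U)/t$ belonging to $A^d(I_n)/t$ for all $n\ge n_0$. By strictness, its leading term is a nonzero class
\[
y\in H^d\bigl(Y,(U\cotimes C)\otimes E'\bigr)[1/\xi]
\]
which comes from each such $I_n$. Multiply by a power of $\xi$ to represent $y$ by a class $y_0$ before localization. The image of $y_0$ for each $U_n$ with $n\ge n_0$ is $\xi$-power torsion, so it is killed by $\xi^2$, by Corollary~\ref{cor:xi}. Lemma~\ref{lem:rank} shows that
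\[
U\cotimes C\longrightarrow\prod_{n\ge n_0}U_n\otimes C
\]
is injective. Since cohomology commutes with products, Proposition~\ref{prop:vanish} gives $\xi^3y_0=0$. This contradiction proves the claim.

Now suppose that $z\in\cH(U)$ maps into $\fL_n$ for all $n\ge n_0$. Choose $r\ge0$ minimal with $t^rz\in\fL$. If $r>0$, then $t^rz$ maps into $t\fL_n$ for all $n\ge n_0$. The claim gives $t^rz\in t\fL$, contradicting minimality. This proves (b).
\end{proof}

\section{The comparison theorem}

We now combine the results of the last two sections. The first step is to express \eqref{eq:main} in terms of lattices.

\begin{lem}\label{lem:criterion}
A $G_\Q$-isomorphism $\psi\colon V(\pi)\to\As(\pi)$ satisfies \eqref{eq:main} for a given $\tau$ if and only if $\psi(\fL_\tau(\pi))$ is stable under $\End(\rho_\tau)$.
\end{lem}
\begin{proof}
For a finite-dimensional $L$-vector space $D$, the rule $\Fil\mapsto\Fil^0(D\otimes B)$ is a bijection from finite filtrations of $D$ to $G_L$-stable $B^+$-lattices in $D\otimes B$, compatible with tensor products \cite[\S10.4]{FF}. The Hodge filtration of $D_\tau$ corresponds to $\rho_\tau\otimes B^+$. Put $D'=\bigotimes_{\sigma\ne\tau}D_\sigma$. The right side of \eqref{eq:main} then corresponds to $\rho_\tau\otimes(D'\otimes B^+)$, which is stable under $\End(\rho_\tau)$.

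Conversely, if $\psi(\fL_\tau(\pi))$ is stable, then it equals $\rho_\tau\otimes\fL'$ for a unique lattice $\fL'\subset D'\otimes B$. This lattice is $G_L$-stable, so it comes from a filtration $\Fil'$ of $D'$. Hence $\psi_\dR(\Fil_\tau)$ is the tensor product of the Hodge filtration of $D_\tau$ with $\Fil'$. If $j$ is a jump of $\Fil'$, then both $m_\tau+j$ and $m_\tau+k_\tau+1+j$ are jumps of $\Fil_\tau$. Lemma~\ref{lem:large} forces $j=0$, which gives \eqref{eq:main}.
\end{proof}

\begin{thm}\label{thm:main}
For every $\pi\in\Pi$, the isomorphism $\psi_\pi$ of Theorem~\ref{thm:psi} satisfies \eqref{eq:main} for all $\tau\in\Sigma$. If $\pi$ does not have complex multiplication, then every $G_\Q$-isomorphism with this property is a scalar multiple of $\psi_\pi$.
\end{thm}
\begin{proof}
Let $k$ be the weight of $\pi$, and fix $\tau$. Apply Theorem~\ref{thm:interp} with $k'=(k_\sigma)_{\sigma\ne\tau}$ and with $\xi(\pi)\ne0$. Let $g\in\mathcal{R}$. By Remark~\ref{rmk:natural}, the operator $\Phi_{g,\tau}$ acts $B$-linearly on $\cH(U)$ and on each $\cH(U_n)$, compatibly with specialization.

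For large $n$, Lemma~\ref{lem:large} shows that $\psi_{\pi'}$ satisfies \eqref{eq:main} at $\tau$ for every $\pi'$ of weight $(n,k')$. By Lemma~\ref{lem:criterion} and Theorem~\ref{thm:psi}(b), the operator $\Phi_{g,\tau}$ preserves $\fL_n$ for these $n$. It therefore preserves $\fL$, by Theorem~\ref{thm:interp}(b). By Theorem~\ref{thm:interp}(a), it then preserves $\fL_n$ for every $n$.

Taking $n=k_\tau$, we find that $\psi_\pi(\fL_\tau(\pi))$ is stable under $\rho_\tau(g)$ for all $g\in\mathcal{R}$. These matrices span $\End(\rho_\tau)$, so Lemma~\ref{lem:criterion} gives \eqref{eq:main}. The isomorphism $\psi_\pi$ does not depend on $\tau$, which proves the first assertion.

Two isomorphisms with this property differ by a $G_\Q$-automorphism $u$ of $\As(\pi)$ preserving all the partial filtrations of $\bigotimes D_\sigma$. On passing to graded pieces, we see that $u$ commutes with the Hodge--Tate projectors of each factor $\rho_\tau\otimes C$. It also commutes with their conjugates under $\rho_\tau(G')$. If $\pi$ does not have complex multiplication, these conjugates generate $\End(\rho_\tau)\otimes C$. Hence $u$ is a scalar.
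\end{proof}

Every cohomological cuspidal representation belongs to $\Pi$ for suitable $w$ and $K$, so this proves Theorem~\ref{thm:intro1}. We record a consequence at primes of bad reduction which does not mention $\psi$.

\begin{cor}
Let $\fp\mid p$, and suppose that $\pi_\fp$ is not a twist of the Steinberg representation. Then Fontaine's monodromy operator on $D(\pi)$ preserves $\Fil_\tau D(\pi)$ for every $\tau$ inducing $\fp$, whatever the other components of $\pi$ above $p$ may be.
\end{cor}
\begin{proof}
Enlarge $L$ so that all the $\rho_\sigma$ are semistable on $G_L$. Under $\psi_\dR$, the monodromy operator is the sum of the monodromy operators of the $D_\sigma$. The operator on $D_\tau$ is zero by local-global compatibility \cite{Skinner}, and the others preserve the right side of \eqref{eq:main}.
\end{proof}

\begin{rmk}
Through $\psi_\pi$, the space $V(\pi)$ becomes a representation of the product $G_L^\Sigma$. It is an external tensor product of de Rham representations, so its multivariable de Rham module in the sense of \cite{BCM} is $\bigotimes D_\sigma$ with its $d$ filtrations. Theorem~\ref{thm:main} identifies this module with $D(\pi)$. This is the formulation proposed for split primes in \cite[\S1.4]{LZ}, as far as filtrations are concerned.
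\end{rmk}

\section{Future directions}\label{sec:future}

We close with some questions which the preceding arguments leave open.
\begin{itemize}
\item
Compare Frobenius structures. When $p$ is unramified in $F$ and prime to the level, there is a crystalline partial Frobenius map for each prime above $p$. One expects $\psi_\pi$ to respect these as well.
\item
Treat other Shimura varieties attached to Weil restrictions. If the factor at $\tau$ has dimension greater than one, the ideals $I_n$ should be replaced by longer resolutions.
\item
Work with complexes. Inverting $\xi$ removes the Eisenstein cohomology, and with it the extensions which motivate the arithmetic applications in \cite{NS1}.
\item
Relate the lattice $\fL$ to the multifiltration and the partial Fontaine operators constructed in \cite{Jiang}.
\end{itemize}

\end{document}
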